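\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Chaotic recurrence of Stokes waves]{Chaotic recurrence of modulated Stokes waves\\ in 2d full water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small Stokes waves on deep water are modulationally unstable. In the cubic Schr\"odinger approximation the modulation grows into a burst, subsides, and returns at regular intervals. We prove that in the full water wave system this recurrence is chaotic on a long time scale. For a Stokes wave of steepness $\e$, the times and positions of the bursts can be prescribed at will up to time $\e^{-2-\gamma}$, subject only to a minimal gap of order $\e^{-2}\log(1/\e)$. The cause is the mean flow induced by the waves, which makes each burst radiate into the stable sidebands.
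\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Chen and Su \cite{CS} proved that long-wave perturbations drive a small deep-water Stokes wave away from the family of Stokes waves. This paper is about what happens afterwards. We follow solutions of the full water wave system through polynomially many cycles of the instability, and show that each cycle can be chosen independently of the earlier ones.

\subsection{Modulational instability and recurrence}
The instability was discovered by Benjamin and Feir \cite{BF}. At the spectral level it was proved by Bridges and Mielke \cite{BM} in finite depth and by Nguyen and Strauss \cite{NS} in infinite depth; see also \cite{BMV}. The nonlinear theorem of \cite{CS} has been followed by nonlinear instability at arbitrary amplitude in finite depth \cite{P1} and by constructions of unstable manifolds \cite{P2,P3}. These results concern the departure from the Stokes wave.

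Lake, Yuen, Rungaldier and Ferguson \cite{LYRF} observed that the modulation peaks and then subsides. Ablowitz, Hammack, Henderson and Schober \cite{AHHS1,AHHS2} found that repeated experiments agree near the wave maker and diverge far from it. Their experiments and simulations support the conjecture that periodically modulated Stokes waves evolve chaotically. We prove a form of this conjecture on a long but finite time interval.

\subsection{Water wave system}
An ideal fluid of unit density occupies $\{y<\eta(x,t)\}$. Gravity equals $1$ and there is no surface tension. The velocity $\mathbf v$ and the pressure $\mathbf p$ satisfy
\begin{equation}\label{euler}
\begin{cases}
\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=-\nabla\mathbf p-(0,1),\quad \operatorname{div}\mathbf v=\operatorname{curl}\mathbf v=0, & y<\eta,\\
\mathbf p=0,\quad \eta_t+\mathbf v_1\eta_x=\mathbf v_2, & y=\eta,\\
\mathbf v\to0, & y\to-\infty.
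\end{cases}
\end{equation}
Local well-posedness in Sobolev spaces is due to Wu \cite{Wu}. We consider solutions of period $2\pi N$, $N\in\mathbb N$, whose elevation has mean zero.

\subsection{Asymptotic models}
To leading order the envelope of a modulated wave solves the focusing cubic Schr\"odinger equation (NLS) \cite{Z}, which we normalize as
\begin{equation}\label{nls}
A_\tau=\mathcal X(A):=iA_{XX}+2i(|A|^2-1)A .
\end{equation}
This approximation was justified for times $O(\e^{-2})$ in \cite{TW,IT}. The NLS is integrable. With one unstable sideband, the gap and the spatial shift between consecutive bursts repeat to leading order \cite{GS}.

The next correction is Dysthe's equation \cite{Dy,CGS}. Chaos in such models was studied by simulation and Melnikov analysis in \cite{AHHS2,CaS}; see also \cite{An} on the breather of the Dysthe equation. Chaotic-like behavior on long finite intervals was proved for some semilinear equations in \cite{GGMP}. We know of no earlier rigorous result on chaotic recurrence for \eqref{euler}.

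\subsection{Basic setting and main result}
The Stokes wave of wavelength $2\pi$ and steepness $\e$ has elevation $\e\cos(x-ct)+O(\e^2)$, where $c=\omega+O(\e^4)$ and $\omega:=1+\e^2/2$. Set
\[
\tau=\tfrac14\e^2t,\qquad X=\sqrt2\,\e\,(x-\tfrac12t),\qquad k=\frac1{\sqrt2\,\e N}.
\]
Envelopes then live on $\mathbb T_k=\mathbb R/(2\pi/k)\mathbb Z$. The plane wave $A=1$ has exactly one unstable pair of sidebands when $1<k<2$. Write $k=2\sin\varphi$ with $\pi/6<\varphi<\pi/2$. The growth rate is $\lambda=2\sin2\varphi$. A single burst is described by the Akhmediev breather \cite{AK}
\begin{equation}\label{AB}
A_*(\tau,X)=e^{-2i\varphi}\,\frac{\cosh(\lambda\tau-2i\varphi)-\cos\varphi\cos kX}{\cosh\lambda\tau-\cos\varphi\cos kX}.
\end{equation}
It solves \eqref{nls}, tends to $1$ as $\tau\to-\infty$ and to $e^{-4i\varphi}$ as $\tau\to+\infty$, and has modulus $1+2\cos\varphi$ at $(0,0)$.

\begin{thm}\label{main}
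For each $\nu\in(0,\frac14]$ there is $\gamma>0$ with the following property. Let $I\subset(1,2)$ be compact and let $\delta>0$. Let $\e$ be sufficiently small, depending on $\nu,I,\delta$, and let $N$ be such that $k\in I$. Let $X_1,\dots,X_J\in\mathbb T_k$ be arbitrary, and let $0=T_0<T_1<\dots<T_J\le\e^{-\gamma}$ be arbitrary subject to
\begin{equation}\label{gap}
T_j-T_{j-1}\ge\frac2\lambda\log\frac1\e .
\end{equation}
Then \eqref{euler} has a smooth $2\pi N$-periodic solution on $0\le t\le4\e^{-2-\gamma}$ such that:
\begin{itemize}
\item At $t=0$ its elevation, slope and surface velocity differ from those of the Stokes wave by at most $C\e^{2-\nu}$, where $C=C(\nu,I,\delta)$.
\item For all $x$ and all $0\le t\le4\e^{-2-\gamma}$,
\begin{equation}\label{mainest}
\Big|\eta(x,t)-\e\Re\Big(e^{-i(x-\omega t)}\prod_{j=1}^JA_*(\tau-T_j,X-X_j)\Big)\Big|\le\delta\e .
\end{equation}
\end{itemize}
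\end{thm}

\begin{rem}[Symbolic dynamics]
Take equality in \eqref{gap}, $X_j\in\{0,\pi/k\}$, and $\delta$ small. Every binary word of length $J\sim\e^{-\gamma}/\log(1/\e)$ is then realized by a water wave. The $j$th symbol is read off from the position of the highest crest at the $j$th burst. All $2^J$ solutions start within $O(\e^{2-\nu})$ of the same Stokes wave. Observing the past bursts to precision $\delta\e$ does not determine where or when the next one occurs.
\end{rem}

\begin{rem}[What is not proved]
The theorem falls short of chaos for all time: we do not construct an invariant horseshoe, and $\gamma$ is small. The solutions are specially chosen, not generic. Unlike in \cite{CS}, the perturbation is not arbitrarily small for fixed $\e$.
\end{rem}

\subsection{Essential ideas and outline of the proof}
\subsubsection{Envelopes beyond the logarithmic time scale}
Errors may grow like $e^{C\tau}$, so comparison with a fixed solution of a model equation gives only $\tau\lesssim\log(1/\e)$. We instead construct a manifold of modulated waves that is invariant up to an exponentially small error. On it the envelope solves the Dysthe equation with a defect of order about $\e^2$, for polynomially long times. The construction uses the usual slow manifold iteration \cite{Mac}, an almost conservation law in analytic norms as in \cite{Tes}, and Kodama's transformation \cite{Kod}. As in \cite{IT}, we pass to exact solutions by the cubic energy estimates of Hunter, Ifrim and Tataru \cite{HIT}.

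\subsubsection{The breather radiates}
After Kodama's transformation, the only first order term that breaks integrability is the mean flow term $A|D||A|^2$. During a burst it changes the $m$th stable sideband by $\e\kappa_m$. The key computation shows that $\kappa_m\ne0$ for all large $m$.

\subsubsection{Each burst steers the next}
We put a small oscillation in the sidebands $\pm m_0$. A burst exchanges energy and momentum with it, in amounts that oscillate rapidly with the time and position of the burst. By the conservation laws, these two amounts determine the complex seed of the next burst. The seed winds around zero as the burst moves around a small rectangle in space-time. We iterate this by degree theory, which tolerates the defect in the envelope equation. The mechanism is related to that of saddle-center loops in finite dimensions \cite{Ler,MHO}.

\subsection{Outline of the paper}
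Section \ref{s2} states the results we quote. Sections \ref{s3} and \ref{s4} reduce \eqref{euler} to the envelope equation. Section \ref{s5} studies the plane wave and the breather, Section \ref{s6} analyzes one burst, and Section \ref{s7} proves Theorem \ref{main}. Appendix \ref{app} shows that $\kappa_m\neq0$.

\subsection{Notations}
We write $\av f$ for the mean of $f$, and $\|f\|^2=\av{|f|^2+|f_X|^2}$ on $\mathbb T_k$. Implied constants may depend on $\nu,I,\delta$, but not on $\e$, $N$ or the schedule $(T_j,X_j)$. Let $M=\lfloor\e^{-\beta}\rfloor$. We write $O^*(x)$ for $O(M^Cx)$ with an absolute exponent $C$. Only finitely many such exponents occur. We fix $\beta=\beta(\nu)>0$ so small that $M^C\le\e^{-\nu/100}$ for all of them, and set $\gamma=\beta/10$.

\section{Preliminaries}\label{s2}

\subsection{Holomorphic coordinates}
Parametrize the surface conformally by $\alpha+W(\alpha,t)$, with $\av W$ imaginary, and let $Q$ be the complex velocity potential. Let $P$ multiply $e^{-i\xi\alpha}$ by $1,\frac12,0$ for $\xi>0$, $\xi=0$, $\xi<0$ respectively. Put
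\[
Y=\frac{W_\alpha}{1+W_\alpha},\qquad R=\frac{Q_\alpha}{1+W_\alpha},\qquad G=P[\bar RY-R\bar Y],\qquad B=P|R|^2 .
\]
Here $R=\mathbf v_1-i\mathbf v_2$ on the surface. By \cite[Section 1 and Appendix A]{HIT}, \eqref{euler} is equivalent to
\begin{equation}\label{WQ}
W_t+(R+G)(1+W_\alpha)=0,\qquad Q_t+(R+G)Q_\alpha-iW+B=0 .
\end{equation}
Differentiating gives Dyachenko's closed polynomial system \cite{Dya}
\begin{equation}\label{YR}
\begin{aligned}
Y_t+R_\alpha&=-G_\alpha+Y(R+G)_\alpha-(R+G)Y_\alpha,\\
R_t-iY&=-RR_\alpha-B_\alpha-GR_\alpha+YB_\alpha .
\end{aligned}
\end{equation}
The unknowns $Y,R$ contain only modes $e^{-i\xi\alpha}$ with $\xi\in N^{-1}\mathbb Z$, $\xi>0$.

\subsection{Cubic energy estimates}
For $f=\sum f_\xi e^{-i\xi\alpha}$ let $\|f\|_{\mathcal W}=\sum(1+|\xi|)^2|f_\xi|$.

\begin{lemma}[{\cite[Theorem 1, Sections 2.3 and 3]{HIT}; see also \cite[Section 3]{IT}}]\label{hit}
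There is $\rho_0>0$ such that the following holds. Let a smooth $2\pi N$-periodic solution satisfy $\|(Y,R)\|_{\mathcal W}\le\rho\le\rho_0$ on $[0,t_1)$. Then it continues past $t_1$. Moreover, for $t\le t_1$ each of the quantities
\[
\|(W_\alpha,R)(t)\|_{H^7\times H^{15/2}},\qquad \|(\dot W,\dot Q-R\dot W)(t)\|_{L^2\times\dot H^{1/2}}
\]
is at most $CN^Ce^{C\rho^2t}$ times its initial value. Here $(\dot W,\dot Q)$ is any solution of the linearization of \eqref{WQ}.
\end{lemma}

The paper \cite{HIT} treats both the line and the circle. Its growth factor is $\exp(C\int\mathfrak A\mathfrak B\,dt)$, with control norms $\mathfrak A,\mathfrak B\lesssim\|(Y,R)\|_{\mathcal W}$. Both $\mathfrak A$ and $\int\mathfrak A\mathfrak B\,dt$ are scale invariant, so changing the period costs at most a power of $N$.

\subsection{Hirota's formula}
For complex $\varphi_j,\vartheta_j^0$, $j=1,2,3$, set
\[
\vartheta_j=2iX\sin\varphi_j+2\tau\sin2\varphi_j+\vartheta_j^0,\qquad
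\Lambda_{ij}=\frac{\sin^2\frac{\varphi_i-\varphi_j}2}{\sin^2\frac{\varphi_i+\varphi_j}2},\qquad
\mathfrak f=\sum_{\mathcal J\subset\{1,2,3\}}\ \prod_{\substack{i,j\in \mathcal J\\ i<j}}\Lambda_{ij}\prod_{j\in \mathcal J}e^{\vartheta_j}.
\]
Let $\mathfrak g^\pm$ be obtained from $\mathfrak f$ by replacing each $\vartheta_j$ with $\vartheta_j\mp2i\varphi_j$. Then $A^\pm=\mathfrak g^\pm/\mathfrak f$ satisfy
\begin{equation}\label{hirota}
A^+A^-=1+\partial_X^2\log\mathfrak f,\qquad \partial_\tau A^\pm=\pm i\big(A^\pm_{XX}+2(A^+A^--1)A^\pm\big).
\end{equation}
This is Hirota's dark soliton formula \cite{Hir}, continued analytically in $X$ and in the parameters; see \cite{AH}. The choice
\begin{equation}\label{choice}
\varphi_1=\varphi,\qquad\varphi_2=\varphi+\pi,\qquad e^{\vartheta^0_1}=e^{\vartheta^0_2}=-\cos\varphi,
\end{equation}
with $e^{\vartheta_3^0}=0$, gives $A^+=A_*$ and $A^-=\bar A_*$.

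\section{Multiscale analysis and derivation of the Dysthe equation}\label{s3}

Define the mass, momentum and energies
\[
\mathcal N=\av{|A|^2},\quad \mathcal P=\Im\av{\bar AA_X},\quad E=\av{|A_X|^2-(|A|^2-1)^2},\quad E_1=\sqrt2\,\av{|A|^2\,|D||A|^2}.
\]
This section and the next prove the following reduction.

\begin{prop}\label{env}
Fix $m_0\in\mathbb N$ and let $\e$ be small. Let $A^0$ be a trigonometric polynomial on $\mathbb T_k$ of degree at most $m_0$ with $\|A^0\|\le2$. There is a curve $A(\tau)$, $0\le\tau\le M^{1/9}$, of trigonometric polynomials of degree at most $3M$, depending continuously on $A^0$, with these properties.
\begin{itemize}
\item[(a)] We have $\|A\|\lesssim1$, $A(0)=A^0+O(\e\|A^0-1\|)$, and
\begin{equation}\label{dysthe}
A_\tau=\mathcal X(A)+\e\,\mathcal K(A)-2\sqrt2\,i\e A|D||A|^2+O^*(\e^2)\quad\text{in }H^1,
\end{equation}
where $\mathcal K(A)=r_1(A_{XXX}+6|A|^2A_X)+r_0(\mathcal NA_X-i\mathcal PA)$ with real absolute constants $r_0,r_1$.
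\item[(b)] There is a smooth solution of \eqref{euler} on $0\le\tau\le M^{1/9}$ for which both $\eta+i\eta_x$ and $R$ equal $\e A(\tau,X)e^{-i(x-\omega t)}+O^*(\e^2)$ uniformly.
\end{itemize}
\end{prop}

\subsection{Slow and fast variables}
Let $\mu=1/N=\sqrt2\,\e k$. Truncate \eqref{YR} to the frequencies
\[
\xi=n+j\mu>0,\qquad0\le n\le M,\quad|j|\le M .
\]
We call $n$ the band. Since $M\mu\ll1$, the pair $(n,j)$ is well defined for all products below. The norm
\[
|f|_\sigma=\sum e^{|n|+\sigma|j|}|f_{n+j\mu}|,\qquad\sigma=M^{-1/2},
\]
is submultiplicative. Factor $e^{i\varpi t}$ out of each mode, where $\varpi=n+j\mu/2$. Since $\varpi$ is additive in $(n,j)$, the truncated system stays autonomous. Its linear part on $(Y_\xi,R_\xi)$ becomes
\[
L=-i\varpi+L_0,\qquad L_0=\begin{pmatrix}0&i\xi\\ i&0\end{pmatrix},\qquad L_0^2=-\xi .
\]
In band $1$ the eigenvector $(\sqrt\xi,1)$ has eigenvalue $i(\sqrt\xi-\varpi)=O(M^2\e^2)$. Its coefficient $\psi_\xi=\frac12(R_\xi+Y_\xi/\sqrt\xi)$ is the slow variable. Let $\chi$ collect the other eigencomponent in band $1$ and all the other bands. The system reads
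\[
\psi_t=\mathcal F(\psi,\chi),\qquad\chi_t=L\chi+\mathcal G(\psi,\chi).
\]
Its nonlinear terms are quadratic and cubic forms of norm $O(M)$. Moreover $\mathcal F(\psi,0)$ has no quadratic term, since such terms lie in even bands.

On the fast variables $L^{-1}$ is bounded, except in band $0$. There $\varpi=\xi/2$, and
\[
L^{-1}=\frac{-i\varpi-L_0}{\xi-\varpi^2},\qquad L^{-2}=\frac{-\varpi^2-\xi+2i\varpi L_0}{(\xi-\varpi^2)^2}
\]
are both $O(\e^{-1})$. Each nonlinear term in \eqref{YR} is a product of some of $Y,R,G,B$, one of them differentiated, and these functions have only frequencies $\xi\ge0$. If the output is in band $0$, then so are all these factors, and the derivative gains $M\mu$. Therefore
\begin{equation}\label{Lg}
\|L^{-1}\|\lesssim\e^{-1},\qquad\text{and the forms in $L^{-1}\mathcal G$ and $L^{-2}\mathcal G$ have norm }O(M).
\end{equation}

\subsection{The slow manifold}
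Set $h_0=0$ and
\[
h_{l+1}(\psi)=L^{-1}\big(Dh_l(\psi)\mathcal F(\psi,h_l)-\mathcal G(\psi,h_l)\big),\qquad\Delta_l=h_{l+1}-h_l .
\]
Complexify by treating the coefficients and their conjugates as independent. Let $\mathcal B_l$ be the ball $|\psi|_\sigma\le(3-l/M)K\e$, where $K$ is a large constant fixed in \S\ref{gev}. We claim that
\begin{equation}\label{iter}
\sup_{\mathcal B_l}|\Delta_l|_\sigma\le CM\e^2(CM^3\e)^l,\qquad0\le l\le M .
\end{equation}
For $l=0$ this follows from \eqref{Lg}. Suppose it holds up to $l-1$. Then on $\mathcal B_{l-1}$ we have $|h_l|_\sigma+|h_{l-1}|_\sigma\lesssim M\e^2$ and $|\mathcal F(\psi,h_l)|_\sigma\lesssim M^2\e^3$. Also
\[
\Delta_l=L^{-1}\Big(D\Delta_{l-1}\,\mathcal F(\psi,h_l)+Dh_{l-1}\big(\mathcal F(\psi,h_l)-\mathcal F(\psi,h_{l-1})\big)-\mathcal G(\psi,h_l)+\mathcal G(\psi,h_{l-1})\Big).
\]
By Cauchy's estimate a derivative costs $CM/\e$ on $\mathcal B_l$. With \eqref{Lg}, the right side is at most $CM^3\e\sup_{\mathcal B_{l-1}}|\Delta_{l-1}|_\sigma$. This proves \eqref{iter}.

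Put $h=h_M$ and let $\psi$ solve
\begin{equation}\label{red}
\psi_t=\mathcal F(\psi,h(\psi)).
\end{equation}
As long as $|\psi|_\sigma\le K\e$, the pair $(\psi,h(\psi))$ solves the truncated system with residual $L\Delta_M=O(\e^{M/2})$.

\subsection{Expansion of the reduced equation}
By \eqref{iter}, $h=h_1+\Delta_1+O^*(\e^4)$. By \eqref{Lg}, the term $L^{-1}Dh_1\mathcal F=-L^{-2}D_\psi\mathcal G(\psi,0)\mathcal F$ in $\Delta_1$ is $O^*(\e^4)$. Hence
\begin{equation}\label{hexp}
h=h^{(2)}+h^{(3)}+O^*(\e^4),
\end{equation}
where $h^{(2)}$ is the quadratic part of $-L^{-1}\mathcal G(\psi,0)$, and $h^{(3)}$ is a cubic form of norm $O^*(1)$ with values in odd bands. Quartic terms in $\psi$ lie in even bands and do not contribute to $\mathcal F$. So up to $O^*(\e^5)$, the right side of \eqref{red} is its linear part plus the cubic part of $\mathcal F(\psi,h^{(2)})$.

Let $\varrho=P|D||\psi|^2$. The parts of $G$ and $B$ quadratic in $\psi$ lie in band $0$. At $\xi=\xi_1-\xi_2>0$ their symbols are $\sqrt{\xi_1}-\sqrt{\xi_2}$ and $1$. In band $0$, $h^{(2)}$ solves $R=\frac12Y-G$ and $Y=\frac\xi2R-\xi B$. Thus, up to $O^*(\e^4)$,
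\begin{equation}\label{band0}
Y=R=-\varrho,\qquad G=\tfrac12\varrho,\qquad B_\alpha=-i\varrho\qquad\text{in band }0 .
\end{equation}
In band $2$, both components of $h^{(2)}$ are bilinear in $\psi$, with smooth real symbols equal to $1$ at $\xi_1=\xi_2=1$.

Now insert these in the right sides of \eqref{YR} and keep band $1$. In terms with a band $0$ factor we may set $\xi=1$ in band $1$, at a cost $O^*(\e^5)$. These terms give $\frac i2\varrho\psi$ in the first equation. The four terms of the second equation give, in order,
\[
-i\varrho\psi,\qquad-i\bar\varrho\psi,\qquad\tfrac i2\varrho\psi,\qquad-i\varrho\psi .
\]
The total contribution to $\psi_t$ is $-\frac i2(\varrho+\bar\varrho)\psi=-\frac i2\psi|D||\psi|^2$.

Terms with a band $2$ factor come only from $-G_\alpha$ and $-B_\alpha$. They are trilinear in $(\psi,\psi,\bar\psi)$, with smooth purely imaginary symbols equal to $0$ and $i$ respectively at $(1,1,1)$. Their contribution to $\psi_t$ has symbol $i/2$ there. We expand it to first order, and use
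\[
\sqrt\xi-\varpi=-\tfrac18(j\mu)^2+\tfrac1{16}(j\mu)^3+O^*(\e^4).
\]
Define $\tilde A$ by $\sum_j\psi_{1+j\mu}e^{-ijkX}=\e\, e^{i\e^2t/2}\tilde A(\tau,X)$, and let $\Pi$ project on $|j|\le M$. Then \eqref{red} becomes
\begin{equation}\label{pre}
\tilde A_\tau=\Pi\Big[\mathcal X(\tilde A)+\e\big(r_1\tilde A_{XXX}+r_2|\tilde A|^2\tilde A_X+r_3\tilde A^2\bar{\tilde A}_X-2\sqrt2\,i\tilde A|D||\tilde A|^2\big)\Big]+O^*(\e^2),
\end{equation}
with real absolute constants $r_1,r_2,r_3$. The error is measured with the weight $e^{\sigma|j|}$. We take $\tilde A(0)=A^0$.

\subsection{A uniform analytic bound}\label{gev}
Let $\hat A$ be $\tilde A$ with its $j$th coefficient multiplied by $e^{\sigma|j|}$. If $j=j_1-j_2+j_3$ and $j_{\rm med}$ is the median of $|j_1|,|j_2|,|j_3|$, then
\[
0\le1-e^{-\sigma(|j_1|+|j_2|+|j_3|-|j|)}\le(4\sigma j_{\rm med})^{1/4}.
\]
Also $\sum(1+|j|)^{1/4}|\hat A_j|\lesssim\|\hat A\|$. So while $\|\hat A\|$ is bounded, \eqref{pre} gives $\hat A_\tau=\Pi\mathcal X(\hat A)+O(\sigma^{1/4})$ in $H^1$. The field $\Pi\mathcal X$ conserves $\mathcal N$ and $E$, and these control $\|\hat A\|$ by the Gagliardo--Nirenberg inequality. Since $\|\hat A(0)\|\le3$ and $\sigma^{1/4}M^{1/9}\to0$, a continuity argument gives $\|\hat A\|\le C$ for $\tau\le M^{1/9}$, with $C$ independent of $K$. We fix $K$ so large that this implies $|\psi|_\sigma\le K\e/2$.

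\subsection{Kodama's transformation}
Let $\mathcal Y_1(A)=iA_X$ and $\mathcal Y_2(A)=iA\,\partial_X^{-1}(|A|^2-\mathcal N)$. Along \eqref{nls} we have $\partial_\tau|A|^2=-2\partial_X\Im(\bar AA_X)$. Using this, one finds
\begin{align*}
D\mathcal Y_1\,\mathcal X-D\mathcal X\,\mathcal Y_1&=-4A^2\bar A_X,\\
D\mathcal Y_2\,\mathcal X-D\mathcal X\,\mathcal Y_2&=2|A|^2A_X+2A^2\bar A_X-2(\mathcal NA_X-i\mathcal PA).
\end{align*}
Set $A=\tilde A+\e(c_1\mathcal Y_1+c_2\mathcal Y_2)(\tilde A)$, where $r_2+2c_2=6r_1$ and $r_3+2c_2=4c_1$. By \S\ref{gev}, removing $\Pi$ from \eqref{pre} costs $O^*(e^{-\sqrt M})$. This proves Proposition \ref{env}(a), with $r_0=-2c_2$.

\section{Error estimates and long-time existence}\label{s4}

We prove Proposition \ref{env}(b). Let $U(t)$ be the pair $(Y,R)$ given by $(\psi,h(\psi))$, with the factors $e^{i\varpi t}$ restored. Then $\|U\|_{\mathcal W}\lesssim\e$. The modes removed by the truncation have weight at least $e^{\sqrt M}$ in $|\cdot|_\sigma$. Hence $U$ solves \eqref{YR} with a residual $\mathfrak e$ satisfying $\|\mathfrak e\|_{H^8}\le e^{-\sqrt M/2}$.

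For $t\ge t'$ let $U^{t'}(t)$ be the exact solution with $U^{t'}(t')=U(t')$. Let $t_*\le4\e^{-2}M^{1/9}$. Suppose that these solutions exist and satisfy
\begin{equation}\label{boot}
\|U^{t'}(t)-U(t)\|_{\mathcal W}\le\e\qquad\text{for }0\le t'\le t\le t_* .
\end{equation}
Lemma \ref{hit} applies with $\rho=C\e$. Its growth factor is at most $e^{CM^{1/9}}$, which therefore bounds $\|U^{t'}(t)\|_{H^7}$.

The derivative $\partial_{t'}U^{t'}$ solves the linearization of \eqref{YR} with data $\mathfrak e(t')$. It comes from a solution $(\dot W,\dot Q)$ of the linearization of \eqref{WQ}, through
\[
\dot Y=(1-Y)^2\dot W_\alpha,\qquad\dot R=(1-Y)\big((\dot Q-R\dot W)_\alpha+R_\alpha\dot W\big).
\]
The data for $(\dot W,\dot Q)$ are found by integrating in $\alpha$, which costs a power of $N$. So Lemma \ref{hit} gives $\|\partial_{t'}U^{t'}(t)\|_{H^{-1}}\le e^{-\sqrt M/3}$. Integrate in $t'$ and interpolate between $H^{-1}$ and $H^7$:
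\[
\|U^{t'}(t)-U(t)\|_{\mathcal W}\lesssim\|U^{t'}(t)-U(t)\|_{H^3}\le e^{-\sqrt M/8}.
\]
This improves \eqref{boot}. By continuity and the continuation statement of Lemma \ref{hit}, the exact solution $U^0$ exists and obeys this bound for $\tau\le M^{1/9}$.

It remains to recover the surface. By \eqref{hexp} and \eqref{band0}, the part of $Y$ with $\xi<\frac12$ is $O^*(\e^3)$. The same holds for $W_\alpha=Y/(1-Y)$, because all frequencies are positive. Therefore $R$, $W_\alpha$ and $-i(W-\av W)$ all equal
\[
\e A\big(\tau,\sqrt2\,\e(\alpha-\tfrac12t)\big)e^{-i(\alpha-\omega t)}+O^*(\e^2).
\]
The normalization $\av\eta=0$ gives $\av W=O(\e^2)$. Since $x=\alpha+\Re W$ and $\eta=\Im W$, part (b) follows. \qed

\section{The plane wave and the breather}\label{s5}

From now on $A$ is as in Proposition \ref{env}, with $\mathcal N(A(0))=1+O(\e^{3/2})$. The complex mKdV field $A_{XXX}+6|A|^2A_X$ commutes with $\mathcal X$ and conserves $\mathcal N,\mathcal P,E$. Hence $\mathcal K$ conserves them too. The remaining explicit terms of \eqref{dysthe} form the Hamiltonian field of $E+\e E_1$. Thus
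\begin{equation}\label{cons}
\mathcal N,\quad\mathcal P,\quad E+\e E_1\quad\text{are constant up to }O^*(\e^2)\text{ on }[0,M^{1/9}].
\end{equation}
We fix the scales
\[
d=\e^{2/3},\qquad\ell=\lambda^{-1}\log(1/d),\qquad z=\e^{1-\nu}\le\e^{3/4}.
\]

\subsection{Coordinates near the plane wave}
When $A$ is near a constant of modulus one, write $A=e^{i\theta}(1+u)$ with $\theta=\arg\av A$. Let $p_m,q_m$ be the coefficients of $e^{imkX}$ in $\Re u$ and $\Im u$. For $|m|\ge2$ let $\Omega_m=|m|k\sqrt{m^2k^2-4}$. Define
\[
a=p_1+\frac{k^2}\lambda q_1,\qquad b=p_1-\frac{k^2}\lambda q_1,\qquad z_m=\frac{\sqrt{\Omega_m}}{|m|k}\,p_m+i\frac{|m|k}{\sqrt{\Omega_m}}\,q_m,\qquad\zeta_m=e^{i\Omega_m\tau}z_m .
\]
The linearization of $\mathcal X$ at $1$ is $\mathcal Lu=iu_{XX}+2i(u+\bar u)$. Under its flow,
\[
a'=\lambda a,\qquad b'=-\lambda b,\qquad\zeta_m'=0,\qquad p_0'=0,\qquad q_0'=4p_0 .
\]
In particular, on the subspace $\{a=0\}$ the operator $e^{\tau\mathcal L}$ has norm $O(1+\tau)$ for $\tau\ge0$. Expanding the energy and the momentum gives
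\begin{equation}\label{EP}
\begin{aligned}
E&=-\frac{2\lambda^2}{k^2}\Re(a\bar b)+\sum_{|m|\ge2}\Omega_m|z_m|^2-4p_0^2+O(\|u\|^3),\\
\mathcal P&=-\frac{2\lambda}k\Im(a\bar b)+\sum_{|m|\ge2}mk|z_m|^2 .
\end{aligned}
\end{equation}
The terms of order $\e$ in \eqref{dysthe} vanish on constants. Also $\mathcal N=1+2p_0+\av{|u|^2}$. So as long as $\|u\|\lesssim d$, we have $p_0=O(d^2)$ and
\begin{equation}\label{quiet}
\theta'=O(d^2),\qquad a'=\lambda a+O(d^2),\qquad b'=-\lambda b+O(d^2),\qquad\zeta_m'=O(d^2).
\end{equation}

Let $a_*=k^2\cos\varphi$. As $\tau\to-\infty$, \eqref{AB} shows that $A_*-1$ has coordinate $a=a_*e^{\lambda\tau}+O(e^{3\lambda\tau})$, and that the rest of it is $O(e^{2\lambda\tau})$. Since $e^{4i\varphi}A_*(\tau)=\bar A_*(-\tau)$, the same holds for $e^{4i\varphi}A_*-1$ as $\tau\to+\infty$, with $b$ in place of $a$ and $-\tau$ in place of $\tau$.

\subsection{Linear waves on the breather}
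For $m\ge2$ write $mk=2\cosh\varsigma$ with $\varsigma>0$. In Hirota's formula take \eqref{choice} and $\varphi_3=\frac\pi2+i\varsigma$, so that $\vartheta_3=imkX-i\Omega_m\tau+\vartheta_3^0$. Let $V_m^\pm$ be the derivative of $A^\pm$ with respect to $e^{\vartheta_3^0}$ at $0$, divided by $-mk\sqrt{\Omega_m}$. By \eqref{hirota}, $(V_m^+,V_m^-)$ solves the complexified linearization of \eqref{nls} at $A_*$. Define
\[
Z_m(\tau)v=\av{\overline{V_m^+}\,v-\overline{V_m^-}\,\bar v}.
\]
Integration by parts shows that
\begin{equation}\label{pair}
v_\tau=D\mathcal X(A_*)v+f\quad\Longrightarrow\quad\frac d{d\tau}Z_mv=Z_mf .
\end{equation}
The number
\[
S_m=\Lambda_{13}\Lambda_{23}=\Big(\frac{e^{2i\varphi}+e^{-2\varsigma}}{1+e^{2i\varphi}e^{-2\varsigma}}\Big)^2
\]
has modulus one. As $\tau\to-\infty$, $V_m^\pm$ is asymptotic to $\Omega_m^{-1/2}e^{\pm\varsigma}e^{imkX-i\Omega_m\tau}$. As $\tau\to+\infty$ it is asymptotic to $e^{\mp4i\varphi}S_m$ times the same function. Consequently
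\begin{equation}\label{Zas}
Z_m(\tau)v=O(m^Ce^{-\lambda|\tau|}\|v\|)+
\begin{cases}e^{i\Omega_m\tau}z_m(v),&\tau\le0,\\ \bar S_me^{i\Omega_m\tau}z_m(e^{4i\varphi}v),&\tau\ge0.\end{cases}
\end{equation}
Define the Melnikov coefficient
\begin{equation}\label{kappa}
\kappa_m=\int_{\mathbb R}Z_m(\tau)\big(-2\sqrt2\,iA_*|D||A_*|^2\big)\,d\tau=O(m^C).
\end{equation}
For $m\le-2$ define the same objects by the reflection $X\mapsto-X$. Then $S_{-m}=S_m$ and $\kappa_{-m}=\kappa_m$.

We have $\mathcal N(A_*)=1$ and $\mathcal P(A_*)=E(A_*)=0$. So $\mathcal K(A_*)$ solves the linearized equation, and it decays as $|\tau|\to\infty$. By \eqref{pair},
\begin{equation}\label{K0}
Z_m\mathcal K(A_*)\equiv0 .
\end{equation}

\begin{lemma}\label{mel}
For every sufficiently large $m$ we have $\inf_{k\in I}|\kappa_m|>0$.
\end{lemma}
The proof is in Appendix \ref{app}.

\section{Analysis of one burst}\label{s6}

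\begin{prop}\label{burst}
Let $[\tau_-,\tau_+]=[\bar T-\ell,\bar T+\ell]\subset[0,M^{1/9}]$, let $|T-\bar T|\le1$, and let $y\in\mathbb T_k$. Suppose that at time $\tau_-$
\begin{equation}\label{entry}
a=a_*d\,e^{-\lambda(T-\bar T)-iky},\qquad b=O(d^2),\qquad\sum m^2|z_m|^2\lesssim\e^{3/2}.
\end{equation}
Then $A=e^{i\theta(\tau_-)}A_*(\tau-T,X-y)+O^*(\e^{3/4})$ in $H^1$ on $[\tau_-,\tau_+]$. Moreover, for $2\le|m|\le3M$,
\begin{equation}\label{kick}
\zeta_m(\tau_+)=S_m\big(\zeta_m(\tau_-)+\e\kappa_me^{i\Omega_mT-imky}\big)+O^*(d^2).
\end{equation}
\end{prop}

\begin{proof}
After a translation and a phase rotation we may assume $T=y=\theta(\tau_-)=0$. Then $\tau_\pm=\pm\ell+O(1)$. Let $v=A-A_*$, and make the bootstrap assumption $\|v\|\le\e^{0.72}$.

\emph{The incoming half.} Fix a large constant $\tau_1$. For $\tau\le\tau_1$, \eqref{dysthe} gives $v_\tau=\mathcal Lv+f$ with
\begin{equation}\label{fb}
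\|f\|\lesssim e^{-\lambda|\tau|}\big(\|v\|+O^*(\e)\big)+\e^{1.44}.
\end{equation}
At $\tau_-$ we have $\|v\|\lesssim\e^{3/4}$ and $a(v)=O(d^3)$. Since $\e^{1.44}/d\le\e^{3/4}$, Duhamel's formula yields
\[
\|v(\tau)\|\lesssim\ell\e^{3/4}+e^{\lambda\tau}\int_{\tau_-}^\tau\|v\|\,d\tau'.
\]
By Gronwall's inequality, $\|v\|\lesssim\ell^2\e^{3/4}$ for $\tau\le\tau_1$.

\emph{The outgoing half.} For $\tau\ge\tau_1$, the function $\tilde v=e^{4i\varphi}v$ solves $\tilde v_\tau=\mathcal L\tilde v+f$, again with \eqref{fb}. We control its unstable coordinate by the conservation laws. By \eqref{entry}, \eqref{EP} and \eqref{cons}, both $E+\e E_1$ and $\mathcal P$ are $O(\e^{3/2})$ along $A$. Also $E_1(A)\lesssim e^{-2\lambda\tau}+\|v\|^2$. Expanding about $A_*$ gives
\[
|DE(A_*)v|+|D\mathcal P(A_*)v|\lesssim\e^{1.44}+\e e^{-2\lambda\tau}.
\]
By \eqref{EP}, up to $O(e^{-2\lambda\tau}\|v\|)$ these two derivatives are fixed nonzero multiples of $e^{-\lambda\tau}\Re a(\tilde v)$ and $e^{-\lambda\tau}\Im a(\tilde v)$. Hence
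\[
|a(\tilde v)|\lesssim\e^{3/4}+e^{-\lambda\tau}\|v\|\qquad(\tau_1\le\tau\le\tau_+),
\]
with a constant independent of $\tau_1$. Apply Duhamel's formula to the component of $\tilde v$ in $\{a=0\}$. For $\tau_1$ large we can absorb the term $e^{-\lambda\tau}\|v\|$, and obtain
\[
\|v(\tau)\|\lesssim(1+\tau)\Big(\ell^2\e^{3/4}+\int_{\tau_1}^\tau e^{-\lambda\tau'}\|v\|\,d\tau'\Big).
\]
Gronwall's inequality gives $\|v\|\lesssim\ell^3\e^{3/4}$. This closes the bootstrap and proves the first claim.

\emph{The sidebands.} The function $A$ has degree at most $3M$, and $A_*$ is uniformly analytic in $X$. So higher derivatives of $v$ are also $O^*(\e^{3/4})$, and
\[
v_\tau=D\mathcal X(A_*)v+\e\mathcal K(A_*)-2\sqrt2\,i\e A_*|D||A_*|^2+O^*(\e^{3/2}).
\]
By \eqref{pair}, \eqref{kappa} and \eqref{K0}, the increment of $Z_mv$ over $[\tau_-,\tau_+]$ is $\e\kappa_m+O^*(\e d+\e^{3/2})$. Now use \eqref{Zas} at $\tau_\pm$. There the modes $|m|\ge2$ of $A_*$ are $O(d^2)$. Replacing the phase $-4\varphi$ by $\theta(\tau_+)$ changes $z_m$ by $O^*(\e^{3/4}d)$. This gives \eqref{kick}.
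\end{proof}

The next lemma computes the seed that a burst leaves behind.

\begin{lemma}\label{seed}
In Proposition \ref{burst}, suppose also that at $\tau_-$ we have $\zeta_{\pm m_0}=ze^{i\Theta}+O^*(\e)$, with $\Theta$ real, and $\zeta_m=O^*(\e)$ for all other $m$. Put $\Psi(T)=\Theta-\arg\kappa_{m_0}-\Omega_{m_0}T$. Then at $\tau_+$,
\begin{equation}\label{ab}
b=a_*d\,e^{\lambda(T-\bar T)-iky}+O^*(\e^{3/4}),\qquad a\bar b=\e z\,\mathcal M(T,y)+O^*(\e^2),
\end{equation}
where
\[
\mathcal M(T,y)=\frac{2k^2|\kappa_{m_0}|}{\lambda^2}\Big(\Omega_{m_0}\cos\Psi(T)\cos(m_0ky)-i\,m_0\lambda\sin\Psi(T)\sin(m_0ky)\Big).
\]
\end{lemma}

\begin{proof}
The formula for $b$ follows from the first claim of Proposition \ref{burst}. By \eqref{kick}, and since $zd^2\le\e^2$, the quantity $|\zeta_{\pm m_0}|^2$ changes across the burst by
\[
2\e z|\kappa_{m_0}|\cos\big(\Psi(T)\pm m_0ky\big)+O^*(\e^2).
\]
Every other $|\zeta_m|^2$ changes by $O^*(\e^2)$. At both ends $\|u\|\lesssim d$, so $\|u\|^3$, $p_0^2$ and $\e E_1$ are $O(\e^2)$. At $\tau_-$ we also have $a\bar b=O(d^3)=O(\e^2)$. Now compare \eqref{EP} at $\tau_-$ and $\tau_+$, using \eqref{cons}. The energy gives the real part of $a\bar b$ and the momentum gives its imaginary part.
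\end{proof}

\section{Chaotic recurrence of the Stokes waves}\label{s7}

We now prove Theorem \ref{main}. Choose $m_0$ large, depending on $I$ and $\delta$, so that Lemma \ref{mel} applies. Append one more burst, with $T_{J+1}=2\e^{-\gamma}$ and $X_{J+1}=0$. Set $t_0=0$, and for $j\ge1$ set $s_j=T_j-\ell$ and $t_j=T_j+\ell$. All these times are below $M^{1/9}$, and \eqref{gap} gives
\begin{equation}\label{wait}
s_{j+1}-t_j\ge\ell .
\end{equation}

\subsection{The initial data}
For $w\in\mathbb C$ with $|w|\le\e$, let $A^0=1+u^0$, where $u^0$ has coordinates $a=w$ and $z_{\pm m_0}=z$, and all others zero. Let $A$ be given by Proposition \ref{env}. Then $\mathcal N(A(0))=1+O(\e^{3/2})$. Since $A(0)=1+O(z)$, the first assertion of the theorem holds for every $w$. It remains to choose $w$.

\subsection{The windows}
Let $\Psi_j$ and $\mathcal M_j$ be the functions in Lemma \ref{seed} for $e^{i\Theta}=S_{m_0}^{\,j-1}$. Choose $(T_j^*,y_j^*)$ as close as possible to $(T_j,X_j)$ with $\cos\Psi_j(T_j^*)=0$ and $\sin(m_0ky_j^*)=0$. Let
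\[
\mathcal Q_j=\Big\{(T,y):\ \Omega_{m_0}|T-T_j^*|\le\frac\pi4,\ \ m_0k|y-y_j^*|\le\frac\pi4\Big\}.
\]
This rectangle lies within $C_I/m_0\le1$ of $(T_j,X_j)$. The real part of $\mathcal M_j$ has opposite strict signs on one pair of opposite sides, and the imaginary part has opposite strict signs on the other pair. Hence
\begin{equation}\label{degM}
|\mathcal M_j|\gtrsim1\ \text{ on }\partial\mathcal Q_j,\qquad\deg(\mathcal M_j,\operatorname{int}\mathcal Q_j,0)=\pm1 .
\end{equation}

\subsection{The induction}
We construct open sets $\mathcal U_0\supset\mathcal U_1\supset\dots\supset\mathcal U_{J+1}$ of parameters $w$ with two properties.
\begin{itemize}
\item[(i)$_j$] For $w\in\overline{\mathcal U_j}$, at time $t_j$ we have $|a|\le d$, $|b|\lesssim d$, and
\[
\theta=-4j\varphi+(j+1)O^*(\e^{3/4}),\qquad\zeta_m=zS_{m_0}^{\,j}\mathbf 1_{|m|=m_0}+(j+1)O^*(\e).
\]
\item[(ii)$_j$] On $\partial\mathcal U_j$ we have $|a(t_j)|\ge\e^{-\nu/2}d^2$, and $\deg(a(t_j),\mathcal U_j,0)\ne0$.
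\end{itemize}
Since $j+1\le M$, (i)$_j$ implies $\sum m^2|z_m|^2\lesssim z^2$ uniformly in $j$. Only this bound on the sidebands is needed for \eqref{quiet} and Proposition \ref{burst}. So the errors in $\theta$ and $\zeta_m$ add from one step to the next, and no constant depends on $j$.

The disc $\mathcal U_0=\{|w|<\e\}$ has both properties, because $a(0)=w+O(\e z)$. Suppose that $\mathcal U_j$ has been constructed.

\emph{The quiet phase.} Let $K_1=2+a_*e^\lambda$. For $w\in\overline{\mathcal U_j}$ let $\tau_e(w)$ be the first time in $[t_j,s_{j+1}]$ at which $|a|=K_1d$, or $s_{j+1}$ if there is none. By \eqref{quiet} and a continuity argument, $\|u\|\lesssim d$ on $[t_j,\tau_e]$. On this interval $\theta$ and the $\zeta_m$ change by $O^*(d^2)$, and
\begin{equation}\label{loc}
a(\tau)=e^{\lambda(\tau-t_j)}\big(a(t_j)+O(d^2)\big),\qquad b(\tau)=O\big(de^{-\lambda(\tau-t_j)}+d^2\big).
\end{equation}
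When $|a|=K_1d$, \eqref{quiet} gives $|a|'>0$. So $\tau_e$ and $\Phi(w):=a(\tau_e(w))$ are continuous.

Let $w\in\partial\mathcal U_j$. By (ii)$_j$, \eqref{wait} and \eqref{loc}, we have $|\Phi(w)|=K_1d$, and the argument of $\Phi(w)$ is within $o(1)$ of that of $a(t_j)$. Therefore $\Phi$ has nonzero degree on $\mathcal U_j$ over every point of the disc $\{|a|<K_1d\}$.

\emph{The burst.} The map $(T,y)\mapsto a_*d\,e^{-\lambda(T-T_{j+1})-iky}$ is a homeomorphism of $\mathcal Q_{j+1}$ onto a subset $\mathcal D$ of that disc. Set
\[
\mathcal U_{j+1}=\Phi^{-1}(\operatorname{int}\mathcal D)\subset\mathcal U_j .
\]
Composing $\Phi$ with the inverse homeomorphism gives a continuous map $(T,y):\overline{\mathcal U_{j+1}}\to\mathcal Q_{j+1}$. It sends boundary to boundary, and by excision it has nonzero degree.

On $\overline{\mathcal U_{j+1}}$ we have $\tau_e=s_{j+1}$, and $b(s_{j+1})=O(d^2)$ by \eqref{wait} and \eqref{loc}. So Proposition \ref{burst} and Lemma \ref{seed} apply with $\bar T=T_{j+1}$. They give (i)$_{j+1}$, since $|a(t_{j+1})|\lesssim\e z/d=\e^{-\nu}d^2$.

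The error $O^*(\e^2)$ in \eqref{ab} is $o(\e z)$. So \eqref{degM} gives $|a(t_{j+1})|\gtrsim\e^{-\nu}d^2$ on $\partial\mathcal U_{j+1}$. By homotopy invariance and the product formula, $(a\bar b)(t_{j+1})$ has nonzero degree on $\mathcal U_{j+1}$ over $0$. By \eqref{ab}, $b(t_{j+1})$ takes values in a fixed open half-plane bounded by a line through $0$. Hence $a(t_{j+1})$ has the same degree. This proves (ii)$_{j+1}$.

\subsection{Conclusion}
By (ii)$_{J+1}$ the set $\mathcal U_{J+1}$ is not empty. Fix $w$ in it. On each quiet interval $[t_j,s_{j+1}]$ we have $A=e^{-4ij\varphi}+O(d)$. On each burst interval $[s_j,t_j]$ we have
\[
A=e^{-4i(j-1)\varphi}A_*(\tau-T,X-y)+O(d)\qquad\text{for some }(T,y)\in\mathcal Q_j .
\]
The breather approaches its limits exponentially. So by \eqref{gap}, for $\tau\le\e^{-\gamma}$ the product in \eqref{mainest} has the same description, with $(T_j,X_j)$ in place of $(T,y)$. Since $A_*$ is Lipschitz, uniformly for $k\in I$, the two differ by at most $C_I/m_0+o(1)$. This is less than $\delta/2$ if $m_0$ is large and $\e$ is then small. Proposition \ref{env}(b) gives \eqref{mainest}, and Theorem \ref{main} is proved. \qed

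\appendix
\section{The Melnikov integral}\label{app}

We prove Lemma \ref{mel}. All estimates are uniform for $k\in I$. In this appendix $c=\cos\varphi$, $u=\lambda\tau$ and $y=kX$.

\subsection{Reduction to a single integral}
Define $s$ by $\cosh s=c^{-1}\cosh u$ and $\Re s>0$. For the breather, $\mathfrak f=2ce^u(\cosh s-\cos y)$, so
\[
|D|^5\log\mathfrak f=-k^5\sum_{j\in\mathbb Z}j^4e^{-s|j|}e^{ijy}.
\]
The derivative of $\log\mathfrak f$ with respect to $e^{\vartheta_3^0}$ at $0$ is $e^{imy-i\Omega_m\tau}g$, where
\[
g=\frac{1-c\Lambda_{13}e^{u+iy}-c\Lambda_{23}e^{u-iy}+S_me^{2u}}{\mathfrak f}=\Gamma_0+\frac{\Gamma_1-i\Gamma_2\sin y}{\cosh s-\cos y},
\]
\[
\Gamma_0=\frac{\Lambda_{13}+\Lambda_{23}}2,\qquad\Gamma_2=\frac{\Lambda_{13}-\Lambda_{23}}2,\qquad\Gamma_1=\frac{e^{-u}+S_me^u}{2c}-\Gamma_0\cosh s .
\]
The Fourier coefficients of $g$ are
\[
g_j=\Gamma_0\mathbf 1_{j=0}+e^{-s|j|}\Big(\frac{\Gamma_1}{\sinh s}-\Gamma_2\sgn j\Big).
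\]
For real $\phi$ we have $Z_m(-i\phi A_*)=-i\av{\phi\,\overline{(\bar A_*V_m^++A_*V_m^-)}}$. By \eqref{hirota}, $\bar A_*V_m^++A_*V_m^-$ is a nonzero multiple of $\partial_X^2(e^{imy-i\Omega_m\tau}g)$, and $|D||A_*|^2=-|D|^3\log\mathfrak f$. Hence $\bar\kappa_m$ is a nonzero multiple of
\[
\mathcal I_m=\int_{\mathbb R}e^{-i\Omega_mu/\lambda}\,\Sigma_m(u)\,du,\qquad\Sigma_m=\sum_{j\in\mathbb Z}j^4e^{-s|j|}g_{j-m}.
\]

\subsection{Deformation of the contour}
The function $\Sigma_m$ is analytic in the strip $-\pi/2<\Im u\le0$, slit from $-i\varphi$ downwards. It decays exponentially as $\Re u\to\pm\infty$. Near the tip of the slit,
\begin{equation}\label{tip}
u=-i\varphi+\tfrac i2s^2\cot\varphi+O(s^4),\qquad-\frac{i\Omega_mu}\lambda=-\frac{\Omega_m\varphi}\lambda+\frac{m^2s^2}2\big(1+O(|s|^2+m^{-2})\big).
\end{equation}
With $p=e^{i\varphi}$ and $q=ie^{-\varsigma}=i/(mk)+O(m^{-3})$, we have
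\[
\Lambda_{13},\ \Lambda_{23}=\Big(\frac{p\mp q}{1\mp pq}\Big)^2=p^2\exp\Big(\mp\frac2m-\frac{i\cot\varphi}{m^2}+O(m^{-3})\Big).
\]
Substituting this and \eqref{tip} gives
\begin{equation}\label{Gam}
\frac{\Gamma_0}{p^2}=1+O(m^{-2}),\qquad\frac{\Gamma_2}{p^2}=-\frac2m+O(m^{-3}),\qquad\frac{\Gamma_1}{p^2}=-s^2-\frac1{m^2}+O(|s|^4+m^{-3}).
\end{equation}

Let $\mathcal C=\{1+re^{\pm i\pi/3}:r\ge0\}$, oriented upwards. Near $-i\varphi$, move the contour to $s=\xi/m$ with $\xi\in\mathcal C$ and $|s|\le s_0$, where $s_0$ is small and fixed. The two endpoints lie on opposite sides of the slit, a fixed distance below the line $\Im u=-\varphi$. From them continue horizontally to $\pm\infty$. On these half-lines $\Re s$ is bounded below, so they contribute $O(e^{-\Omega_m\varphi/\lambda-c'm^2})$ for some $c'>0$.

On $\mathcal C$ we have $\Re\xi\ge|\xi|/2\ge1/2$. By \eqref{Gam}, $m^{-4}\Sigma_m$ is uniformly bounded on this part of the contour. It is a Riemann sum, and for fixed $\xi$ it converges to $p^2H(\xi)$, where
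\[
H(\xi)=e^{-\xi}+\int_{\mathbb R}x^4e^{-\xi t}\Big(2\sgn(x-1)-\xi-\frac1\xi\Big)dx,\qquad t=|x|+|x-1| .
\]
By \eqref{tip}, the factor $e^{-i\Omega_mu/\lambda}$ is $O(e^{-\Omega_m\varphi/\lambda-|\xi|^2/8})$ there. Dominated convergence gives
\[
\lim_{m\to\infty}m^{-2}e^{\Omega_m\varphi/\lambda}|\mathcal I_m|=2\pi|C_*|\cot\varphi,\qquad C_*=\frac1{2\pi i}\int_{\mathcal C}e^{\xi^2/2}H(\xi)\,\xi\,d\xi .
\]

\subsection{The constant}
Let $\mathfrak n(t)=(2\pi)^{-1/2}e^{-t^2/2}$. For $l=0,1,2$ the integral $\frac1{2\pi i}\int_{\mathcal C}\xi^le^{\xi^2/2-\xi t}d\xi$ equals $\mathfrak n(t)$, $t\,\mathfrak n(t)$ and $(t^2-1)\mathfrak n(t)$ respectively. Therefore
\[
C_*=\mathfrak n(1)+\int_{\mathbb R}x^4\big(2t\sgn(x-1)-t^2\big)\mathfrak n(t)\,dx .
\]
On $0<x<1$ we have $t=1$. On the two half-lines we use $t$ as the variable. This gives
\[
C_*=\frac25\,\mathfrak n(1)+\frac1{32}\int_1^\infty(-2t^6+4t^4+14t^2)\,\mathfrak n(t)\,dt=\frac1{40}\Big(\mathfrak n(1)-5\int_1^\infty\mathfrak n(t)\,dt\Big),
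\]
where the last step is integration by parts. Finally $\mathfrak n(1)=\int_1^\infty(1+t^{-2})\mathfrak n\,dt<2\int_1^\infty\mathfrak n\,dt$, so $C_*<0$. Thus for large $m$ we have $\kappa_m\ne0$ for all $k\in I$. Since $\kappa_m$ is continuous in $k$, Lemma \ref{mel} follows. \qed

\begin{rem}
As a check, replace $A|D||A|^2$ by $(|A|^2-1)A$, which preserves integrability. Then $x^4$ becomes $|x|^3$, and the same computation gives $\frac14\mathfrak n(1)-\frac14\mathfrak n(1)=0$, as it should.
\end{rem}

\end{document}
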